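# The Poisson bracket conjecture is false in every dimension greater than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polterovich conjectured that the Poisson bracket invariant of a finite open cover of a closed symplectic manifold is at least a constant divided by the largest displacement energy of its members. This is a theorem for surfaces. We show that it fails on every closed symplectic manifold of dimension at least four, where both quantities can be made arbitrarily small at the same time. On simply connected manifolds it fails even for covers by small symplectic balls. We also prove that the conjectured inequality holds for covers of bounded multiplicity on all closed symplectic manifolds, and for covers by symplectic balls on essential manifolds such as tori.

## 1. Introduction

Entov and Polterovich [EP17], following [BEP], obtain Hamiltonian chords from lower bounds on the Poisson bracket of two functions constrained on four sets. A central problem about Poisson bracket invariants is whether this kind of rigidity is uniform in the number of sets.

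Throughout, $(M^{2n},\omega)$ is a closed connected symplectic manifold. Volumes are taken with respect to $\Omega=\omega^n/n!$, and $\|\cdot\|$ is the uniform norm. Covers are finite, and partitions of unity are finite and smooth. For a partition of unity $f=(f_1,\dots,f_N)$ put
$$\nu(f)=\max_{x,y\in[-1,1]^N}\Big\|\Big\{\sum x_if_i,\sum y_jf_j\Big\}\Big\| .$$
The *Poisson bracket invariant* $pb(\mathcal U)$ of an open cover $\mathcal U=\{U_i\}$ is the infimum of $\nu(f)$ over all $f$ with $\operatorname{supp}f_i\subset U_i$ [P12].

The *displacement energy* $e(A)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over Hamiltonians whose time-one map displaces $\bar A$ from itself. Put $e(\mathcal U)=\max_i e(U_i)$.

**Poisson bracket conjecture** (Polterovich [P14, Question 8.1]; see also [BLT]). *There is $c=c(M,\omega)>0$ such that $pb(\mathcal U)\,e(\mathcal U)\ge c$ for every cover $\mathcal U$ by displaceable open sets.*

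The conjecture arose as a noise–localization uncertainty principle for quantum measurements. Its weak form asks only for a positive lower bound on $pb(\mathcal U)$ that is independent of the displaceable cover.

### Previous results

* A displaceable cover admits no Poisson commuting partition of unity [EP06]. The first quantitative bound is in [EPZ]. For covers by $N$ sets one has $pb(\mathcal U)\,e(\mathcal U)\ge c/N^2$ [P14, PR].
* Say that $\mathcal U$ has *degree* at most $d$ if each member meets at most $d$ others. Lower bounds that decay with $d$ were proved, under hypotheses on $M$ or on the sets, by Polterovich [P14], Seyfaddini [Se], Ishikawa [Is], Tanny [Ta] and Buhovsky–Tanny [BT].
* Buhovsky, Logunov and Tanny [BLT] proved the conjecture for surfaces; see also Payette [Pa] and Shi–Lu [SL]. In all dimensions, [BLT] also proves $pb(\mathcal U)\ge c/r^2$ for covers by sets of small diameter $r$.

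For $n\ge2$ the conjecture has remained open. See [Zh] for a recent account.

### New results

**Theorem A.** *Let $n\ge2$. Let $B\subset M$ be a nonempty connected open set such that $\pi_1(B)\to\pi_1(M)$ is onto. For every $\varepsilon>0$ there is a cover $\mathcal U$ of $M$ by images of $B$ under Hamiltonian diffeomorphisms with $pb(\mathcal U)<\varepsilon$.*

**Corollary B.** *Let $n\ge2$. For every $\varepsilon>0$ there is an open cover of $M$ with $e(\mathcal U)<\varepsilon$ and $pb(\mathcal U)<\varepsilon$. If $M$ is simply connected, its members can be taken to be symplectic balls. Thus the conjecture and its weak form fail on every closed symplectic manifold of dimension at least four.*

Fix an $\omega$-compatible Riemannian metric and put $\ell(f)=\max_M\sum_i|df_i|$. Then $\nu(f)\le\ell(f)^2$. The next theorem gives an explicit counterexample, with a rate.

**Theorem C.** *Let $n\ge2$.*

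1. *There is a constant $C$ such that, for all large $N$, there is a partition of unity $f$ with at most $N$ members satisfying $\ell(f)\le C$ and $\max_i e(\operatorname{supp}f_i)\le CN^{-2+2/n}$.*
2. *For every $L$ there is $c>0$ such that every partition of unity with $N$ members and $\ell(f)\le L$ satisfies $\max_i e(\operatorname{supp}f_i)\ge cN^{-2+2/n}$.*

Slightly enlarging the supports in part 1 gives covers with $pb(\mathcal U)\,e(\mathcal U)=O(N^{-2+2/n})$. So the exponent $2$ in the known bound $c/N^2$ is the best one valid in all dimensions.

Theorem A rests on an approximation theorem. Call a diffeomorphism *exact* if it is the time-one map of a time-dependent vector field $X_t$ such that each form $\iota_{X_t}\Omega$ is exact.

**Theorem D.** *Let $n\ge2$, let $h$ be an exact diffeomorphism of $M$, and let $\varepsilon>0$. There are a partition of unity $(g_j)$ with $\ell(g)<\varepsilon$ and Hamiltonian diffeomorphisms $\phi_j$ such that $\phi_j$ is $\varepsilon$-close to $h$ on $\operatorname{supp}g_j$.*

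By the Eliashberg–Gromov theorem, such approximation on all of $M$ is impossible unless $h$ is symplectic.

The last two theorems give cases in which the conjecture survives. The *multiplicity* of a cover is the largest number of members with a common point.

**Theorem E.** *For every $n\ge1$ and every displaceable open cover of $M$ of multiplicity $m$ and degree at most $d$,*
$$pb(\mathcal U)\,e(\mathcal U)\ \ge\ \max\Big\{\frac1{2m^4},\ \frac1{2(d+1)^2}\Big\}.$$

Recall that $M$ is *essential* if its fundamental class has nonzero image in the homology of $K(\pi_1(M),1)$. This holds whenever $[\omega]$ vanishes on $\pi_2(M)$, since $[\omega]$ is then pulled back from $K(\pi_1(M),1)$.

**Theorem F.** *There is $c_n>0$ with the following property. If $M$ is essential and every loop in every $U_i$ is contractible in $M$, then*
$$pb(\mathcal U)\ge c_n\big(\max_i\operatorname{vol}U_i\big)^{-1/n}.$$
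*In particular, $pb(\mathcal U)\,e(\mathcal U)\ge c_n$ for every cover of an essential manifold by displaceable symplectic balls.*

So for covers by balls the conjecture is true on $T^{2n}$ and false on $\mathbb{CP}^n$ for $n\ge2$. Theorem F also shows that the hypothesis on $\pi_1$ in Theorem A cannot be dropped. We do not determine the optimal decay of $pb\cdot e$ with $N$ in a fixed dimension. It lies between $N^{-2}$ and $N^{-2+2/n}$.

### The idea

Removing a set of codimension two can make a symplectic domain much smaller. This goes back to Biran's Lagrangian barriers [Bi] and was developed in [SSVZ, HHO, OS]. Products of planar grids appear as barriers in the work of Opshtein and Schlenk [OS].

Our observation is that a partition of unity can perform such a removal at almost no cost in $\ell$. One averages over many translates of the removed set, as in the Federer–Fleming deformation argument. We combine this with moving many small cells at once, in the spirit of Katok [Ka].

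Theorems A, C(1) and D use no holomorphic curves. Section 2 alone disproves the conjecture.

We will twice use the following estimate. If $u_j\ge0$ and $U=\sum u_j>0$, then
$$\sum_j|d(u_j/U)|\le\frac2U\sum_j|du_j|.\tag{1}$$

## 2. An explicit counterexample

Fix $s>0$ and put $S=[-s,s]^2$ and $D=(-10s,10s)^2$. A *$\rho$-grid* is a translate of $(\rho\mathbb Z\times\mathbb R)\cup(\mathbb R\times\rho\mathbb Z)$. Its *cells* are the components of its complement in the plane.

**Lemma 2.1.** *Let $\Gamma_1,\dots,\Gamma_n$ be $\rho$-grids with $\rho\le s$. Every compact set $K\subset S^n\setminus(\Gamma_1\times\dots\times\Gamma_n)$ is displaced by the time-one map of a Hamiltonian with compact support in $D^n$ and values in $[0,n\rho^2]$.*

*Proof.* By compactness there is $r>0$ such that every $z=(z_1,\dots,z_n)\in K$ has a coordinate with $\operatorname{dist}(z_l,\Gamma_l)\ge r$.

Fix $l$. In each cell of $\Gamma_l$ that meets $S$, choose a smooth closed disc $\Delta$ containing the points of the cell at distance at least $r$ from $\Gamma_l$. Its area is less than $\rho^2$. Put $\Delta'=\Delta+(5s,0)$. All these discs are pairwise disjoint, and the discs $\Delta'$ lie in $D\setminus S$.

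Join each $\Delta$ to its $\Delta'$ by an arc in $D$ that avoids the other discs and the arcs already chosen. This is possible because the complement stays connected at each step. Thickening gives pairwise disjoint open discs $E\Subset D$, with $E\supset\Delta\cup\Delta'$ and with area $A<2\rho^2$.

By Moser's theorem we can identify $E$ symplectically with $\{w\in\mathbb C:\pi|w|^2<A\}$ in such a way that $\Delta'=-\Delta$. The function $\frac12(A-\pi|w|^2)$ generates a half turn. Cut it off near $\partial E$ and sum over all $E$. We obtain a compactly supported function $H_l:D\to[0,\rho^2]$ whose time-one map sends each $\Delta$ to $\Delta'$.

The time-one map of $\sum_lH_l(z_l)$ moves at least one coordinate of every $z\in K$ out of $S$. Hence it maps $K$ out of $S^n$. Finally, multiply this Hamiltonian by a cutoff function that equals $1$ near the trajectories starting in $K$. ∎

**Proof of Theorem C(1).** For small $s$, fix a partition of unity $(u_\alpha)$ on $M$ such that each $u_\alpha$ is supported in the subset $S^n$ of a Darboux chart $D^n$. Constants below depend only on these choices.

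Let $k\ge3$ be an integer and put $\rho=sk^{1-n}$. Fix a $\rho$-grid $\Gamma$, and set $\Gamma^j=\Gamma+(j\rho/k,j\rho/k)$ for $0\le j<k$. Choose functions $\chi_j:\mathbb R^2\to[0,1]$ that equal $1$ near $\Gamma^j$, are supported within distance $\rho/3k$ of $\Gamma^j$, and satisfy $|d\chi_j|\le Ck/\rho$. A point of the plane lies in at most two of their supports, one for each of its coordinates.

For $J=(j_1,\dots,j_n)\in\{0,\dots,k-1\}^n$ put
$$\chi_J(z)=\prod_l\chi_{j_l}(z_l),\qquad g_J=\frac{1-\chi_J}{\sum_I(1-\chi_I)} .$$
Each point lies in the supports of at most $2^n$ of the functions $\chi_J$. So the denominator is at least $k^n-2^n\ge k^n/2$, and (1) gives
$$\sum_J|dg_J|\le C'k^{-n}\cdot k/\rho=C'/s .$$

Put $f_{\alpha J}=u_\alpha g_J$, where $g_J$ is read in the chart of $u_\alpha$. This is a partition of unity with $O(k^n)$ members, and $\ell(f)$ is bounded independently of $k$. The support of $f_{\alpha J}$ is a compact subset of $S^n\setminus\prod_l\Gamma^{j_l}$. By Lemma 2.1 its displacement energy is at most $ns^2k^{2-2n}$. Take $k$ comparable to $N^{1/n}$. ∎

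**Lemma 2.2.** *Suppose a partition of unity satisfies $\sum_i|df_i(v)|\le L|v|$ for all tangent vectors $v$, in some Riemannian metric. Then every closed curve of length less than $2/L$ lies in one of the sets $\{f_i>0\}$.*

*Proof.* Let $x$ be a point of the curve. If $f_i$ vanishes somewhere on the curve, its total variation along the curve is at least $2f_i(x)$. If this happens for all $i$, the variations add up to at least $2$, so the length is at least $2/L$. ∎

**Proof of Theorem C(2).** Let $T_\rho$ be the product of $n$ circles of radius $\rho$, centered in a fixed Darboux chart. For small $\rho$, Chekanov's theorem gives $e(T_\rho)\ge\pi\rho^2$ [Ch, CS].

Any $N$ points of $T_\rho$ lie on a closed curve of length at most $C\rho N^{1-1/n}$. To see this, cut the torus into $\lceil N^{1/n}\rceil^n$ equal cubes, order them so that consecutive cubes are adjacent, and visit the points cube by cube.

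Take $\rho=c'N^{-1+1/n}$, with $c'$ so small that this length is less than $2/L$. By Lemma 2.2, the functions $f_i$ cannot all have zeros on $T_\rho$. So some support contains $T_\rho$. ∎

## 3. Removing sets of codimension two

In Sections 3–5 we assume $n\ge2$.

Call a family $\mathcal A$ of compact subsets of $M$ *ample* if, for every $\varepsilon>0$, there is a partition of unity $g$ with $\ell(g)<\varepsilon$ such that each $\operatorname{supp}g_j$ lies in a member of $\mathcal A$. Ample families have two basic properties.

* **(A1)** The image of an ample family under a diffeomorphism is ample.
* **(A2)** Suppose $\mathcal A$ is ample, and an ample family $\mathcal A_K$ is given for each $K\in\mathcal A$. Then $\{K\cap K':K\in\mathcal A,\ K'\in\mathcal A_K\}$ is ample.

Property (A1) holds because $M$ is compact. For (A2), first choose a partition $(g_j)$ for $\mathcal A$, with $\operatorname{supp}g_j\subset K_j$. Then choose a partition $(g_{jk})_k$ for each $\mathcal A_{K_j}$. If all of these have $\ell<\varepsilon$, the partition $(g_jg_{jk})$ has $\ell<2\varepsilon$.

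Call a compact set *thin* if it lies in a finite union of submanifolds of codimension at least two. Call a map *$\delta$-small* if it moves every point by less than $\delta$.

**Lemma 3.1.** *Let $Z$ be thin and let $\delta>0$. The compact sets $K$ such that $\tau(K)\cap Z=\emptyset$ for some $\delta$-small Hamiltonian diffeomorphism $\tau$ form an ample family.*

*Proof.* Choose functions $H_1,\dots,H_q$ whose Hamiltonian vector fields span every tangent space. For $s\in\mathbb R^q$ let $\tau_s$ be the time-one map of $\sum s_lH_l$. Choose a closed cube $I$ about $0$ so small that $\tau_s$ is $\delta$-small for $s\in I$, and $s\mapsto\tau_s(x)$ is a submersion near $I$ for every $x$.

Let $ds$ be normalized Lebesgue measure on $I$. By compactness, its pushforwards under these submersions have uniformly bounded densities. So there is $C$ with
$$\int_Iu(\tau_s(x))\,ds\le C\int_Mu\,\Omega\tag{2}$$
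for all $x\in M$ and all continuous $u\ge0$.

The set $Z$ has zero $(2n-1)$-dimensional Hausdorff measure. Cover it by finitely many open balls, of radii $r_a$, with $\sum r_a^{2n-1}$ as small as we like. Choose cutoff functions $\chi_a$ that equal $1$ on these balls, are supported in the doubled balls, and satisfy $|d\chi_a|\le2/r_a$. Then $\chi=1-\prod_a(1-\chi_a)$ equals $1$ near $Z$, and $\int_M(\chi+|d\chi|)\,\Omega$ is as small as we like.

Given $\eta\in(0,1)$, inequality (2) therefore lets us arrange that
$$\int_I\big(\chi\circ\tau_s+|d(\chi\circ\tau_s)|\big)\,ds<\eta$$
at every point of $M$. The integrand is uniformly continuous on $I\times M$. So the same inequality holds everywhere for a Riemann sum, that is, for the average over suitable points $s_1,\dots,s_p\in I$.

Put $u_j=(1-\chi\circ\tau_{s_j})/p$ and $g_j=u_j/\sum_k u_k$. By (1), $\ell(g)\le2\eta/(1-\eta)$. Moreover $\tau_{s_j}(\operatorname{supp}g_j)$ misses $Z$. ∎

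## 4. Proof of Theorem D

Call a diffeomorphism $h$ *soft* if, for every $\delta>0$, the compact sets on which $h$ is $\delta$-close to some Hamiltonian diffeomorphism form an ample family. We must show that exact diffeomorphisms are soft.

A diffeomorphism that is a uniform limit of soft ones is soft. A composition of soft diffeomorphisms is also soft. Indeed, if $\phi_i$ is $\delta$-close to $h_i$ on $K_i$ for $i=1,2$, then $\phi_2\phi_1$ is $(1+\operatorname{Lip}h_2)\delta$-close to $h_2h_1$ on $K_1\cap\phi_1^{-1}(K_2)$. Now apply (A1) and (A2).

A *box* is a Darboux chart $D\times D'$, where $D\subset\mathbb R^2$ and $D'\subset\mathbb R^{2n-2}$ are open cubes and the chart extends to a neighborhood of the closure. We write points of a box as $(z,w)$, and we write $\phi_u^t$ for the Hamiltonian flow of a function $u$.

**Lemma 4.1.** *Let $D\times D'$ be a box, and let $a\in C_c^\infty(D)$ and $b\in C_c^\infty(D')$. The map*
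$$h(z,w)=\big(\phi_a^{b(w)}(z),\,w\big),$$
*extended to $M$ by the identity, is soft.*

*Proof.* Fix $\delta>0$. The main step is the following claim, in which the order of the choices matters.

> **Claim.** There is a thin set $Z_1$ such that, for every neighborhood $O_1$ of $Z_1$, there is a thin set $Z_2$ with this property: for every neighborhood $O_2$ of $Z_2$, some Hamiltonian diffeomorphism $\Psi$ is $\delta$-close to $h$ outside $O_1\cup O_2$.

Our $\Psi$ will be supported in the box, so we may use Euclidean distances there.

*Choice of $Z_1$.* Subdivide $D$ into equal open squares $Q$ of diameter $\rho$, with centers $c_Q$. Here $\rho$ is small in terms of $\delta$, $a$ and $b$ only. Let $\Gamma$ be the union of the boundaries of the squares, and let $P$ be their set of vertices. Put $Z_1=P\times\overline{D'}$.

*Choice of $Z_2$.* The given set $O_1$ contains $V\times\overline{D'}$, where $V$ is a union of small open $\ell^1$-balls about the points of $P$. Each $Q\setminus V$ is a convex octagon of smaller area than $Q$. Choose a concentric open square $Q^\circ\Subset Q$ with larger area than this octagon. Choose $\kappa_Q\in C_c^\infty(Q,[0,1])$ equal to $1$ on $Q^\circ$, and put
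$$\tilde a=a+\sum_Q\kappa_Q\cdot\big(a(c_Q)-a\big).$$
Then $\tilde a\in C_c^\infty(D)$ is constant on each $Q^\circ$, and $\|\tilde a-a\|\le\rho\|da\|$.

Now subdivide $D'$ into equal open cubes $R$, with centers $c_R$, of diameter $\rho'\le\rho$ so small that
$$\rho'\,\|db\|\,\|d\tilde a\|\le\rho.\tag{3}$$
Let $\Gamma'$ be the union of their boundaries, and put $Z_2=\Gamma\times\Gamma'$.

*Construction of $\Psi$.* Choose $r>0$ such that $O_2$ contains every point $(z,w)$ of the box with $\operatorname{dist}(z,\Gamma)<r$ and $\operatorname{dist}(w,\Gamma')<r$. Let $Q_r\subset Q$ and $R_r\subset R$ be the sets of points at distance at least $r$ from $\Gamma$ and from $\Gamma'$, respectively.

The compact convex set $Q_r\setminus V$ has smaller area than $Q^\circ$. By Moser's theorem, some compactly supported area-preserving diffeomorphism of $Q$ maps it into $Q^\circ$. These maps combine to a diffeomorphism $\theta$ of $D$. The symplectomorphism $\Theta=\theta\times\mathrm{id}$ of the box moves points by at most $\rho$. It maps the complement of $O_1\cup O_2$ in the box into
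$$G=\Big\{(z,w):\ z\in\bigcup Q^\circ\ \text{ or }\ w\in\bigcup R_r\Big\}.$$

Choose $\kappa_R\in C_c^\infty(R)$ equal to $1$ near $R_r$, and put $\hat b=\sum_Rb(c_R)\kappa_R$. The time-one map of a product Hamiltonian $u(z)v(w)$ is
$$\phi_{uv}(z,w)=\big(\phi_u^{v(w)}(z),\ \phi_v^{u(z)}(w)\big).$$
Define
$$\Phi=\phi_{ab}\circ\phi_{\tilde ab}^{-1}\circ\phi_{\tilde a\hat b}.$$
Since each function is conserved by its own flow,
$$\Phi(z,w)=\Big(\phi_a^{b(w^*)}(z^*),\ \phi_b^{(a-\tilde a)(z^*)}(w^*)\Big),$$
where
$$w^*=\phi_{\hat b}^{\tilde a(z)}(w),\qquad z^*=\phi_{\tilde a}^{\hat b(w)-b(w^*)}(z).$$
In particular, $|\Phi(z,w)-h(z^*,w^*)|\le\rho\|da\|\|db\|$.

The flow of $\hat b$ preserves each cube $R$ and fixes $\Gamma'$, so $|w^*-w|\le\rho$ everywhere. For $(z,w)\in G$ we also have $|z^*-z|\le\rho$, as follows.

* If $z\in Q^\circ$, then $d\tilde a(z)=0$, so $z^*=z$.
* If $w\in R_r$, then $w^*=w$ and $|\hat b(w)-b(w)|\le\rho'\|db\|$. Now use (3).

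Hence $|\Phi-h|\le C\rho$ on $G$, where $C$ depends only on $a$ and $b$.

The conjugate $\Psi=\Theta^{-1}\Phi\Theta$ is generated by a Hamiltonian with compact support in the box, so it extends to $M$. Outside $O_1\cup O_2$ it is $C'\rho$-close to $h$, where $C'$ again depends only on $a$ and $b$. This proves the Claim.

*Conclusion.* By Lemma 3.1, there is an ample family of sets $K$ such that $\tau_1(K)\cap Z_1=\emptyset$ for some $\delta$-small Hamiltonian diffeomorphism $\tau_1$. For each such $K$, choose a neighborhood $O_1$ of $Z_1$ and $\delta'\in(0,\delta)$ such that $O_1$ has distance at least $\delta'$ from $\tau_1(K)$. The Claim provides $Z_2$.

By Lemma 3.1 and (A1), there is an ample family of sets $K'$ such that $\tau_2\tau_1(K')\cap Z_2=\emptyset$ for some $\delta'$-small Hamiltonian diffeomorphism $\tau_2$. The compact set $\tau_2\tau_1(K\cap K')$ misses $O_1$ and some neighborhood $O_2$ of $Z_2$. With $\Psi$ from the Claim, $\Psi\tau_2\tau_1$ is $(1+2\operatorname{Lip}h)\delta$-close to $h$ on $K\cap K'$. By (A2), $h$ is soft. ∎

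**Proof of Theorem D.** Let $\mathfrak s$ be the set of smooth vector fields all of whose time-$t$ maps are soft. By the Lie–Trotter product formula, $\mathfrak s$ is a vector space. It contains every smooth field that is a uniform limit of its elements, because the flows then converge uniformly.

In a box, let $\sigma$ be the volume form of $D'$, pulled back to $D\times D'$. By Lemma 4.1, $\mathfrak s$ contains the field $X$ defined by $\iota_X\Omega=d(a(z)b(w)\sigma)$. Sums of products $a(z)b(w)$ are $C^1$-dense in $C_c^\infty(D\times D')$. So $\mathfrak s$ contains the field defined by $\iota_X\Omega=d(F\sigma)$, for every $F\in C_c^\infty(D\times D')$.

At a point $x\in M$, the $z$-plane of a box can be any symplectic plane in $T_xM$. Thus, up to scale, $\sigma_x$ can be any form $\iota_u\iota_v\Omega$ with $\omega(u,v)\ne0$. Such pairs $(u,v)$ are dense, so these forms span $\Lambda^{2n-2}T_x^*M$. Hence the forms $\sigma$ of finitely many boxes give a frame near $x$. Using a partition of unity, we can write every $(2n-2)$-form on $M$ as a finite sum of forms $F\sigma$.

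So $\mathfrak s$ contains every field $X$ for which $\iota_X\Omega$ is exact. The time-one map of a time-dependent field of this kind is a uniform limit of compositions of flows of autonomous ones. It is therefore soft. ∎

## 5. Proof of Theorem A and Corollary B

Choose a self-indexing Morse function $H$ on $M$ with a single minimum, and let $\gamma_t$ be its descending gradient flow. Let $Y$ be the union of the unstable manifolds of the critical points of index at most $1$. This is a bouquet of circles, and $\pi_1(Y)\to\pi_1(M)$ is onto.

Let $Z_0$ be the union of the stable manifolds of the other critical points. It equals $\{x:H(\gamma_t(x))\ge2\text{ for all }t\ge0\}$, so it is compact and thin. Note that $\bigcap_{t\ge0}\gamma_t(\{H\le3/2\})=Y$. It follows that any compact set disjoint from $Z_0$ is carried by $\gamma_t$, for large $t$, into any given neighborhood of $Y$.

Let $B$ be as in Theorem A.

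**Lemma 5.1.** *Let $A\subset M$ be compact with $\operatorname{vol}A<\operatorname{vol}B$. There are a neighborhood $A'$ of $A$ and a thin set $Z$ such that every compact set $K\subset A'\setminus Z$ is mapped into $B$ by an exact diffeomorphism.*

*Proof.* Let $A'$ be a compact neighborhood of $A$ with smooth boundary and $\operatorname{vol}A'<\operatorname{vol}B$. Add finitely many arcs to $Z_0$ to obtain a connected thin set $Z$ that meets every component of $M\setminus A'$. Given $K$, we may enlarge it to $A'\setminus O$, where $O$ is a small connected open neighborhood of $Z$. Then $M\setminus K$ is connected.

*Step 1: a smooth isotopy.* Some ambient isotopy moves $Y$ into $B$. To construct it, first move a small ball around the minimum into $B$. The rest of $Y$ consists of disjoint smooth arcs. By the hypothesis on $\pi_1$, they are homotopic, relative to their ends and outside the ball, to arcs in $B$. Since $\dim M\ge4$, a generic such homotopy is an isotopy, and it extends to $M$.

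Precomposing with $\gamma_t$ for large $t$, we get a diffeomorphism $u$, isotopic to the identity, with $u(K)\subset B$.

*Step 2: correcting the volume.* Put $B'=u^{-1}(B)$ and $\Omega'=u^*\Omega$. The compact sets $K$ and $M\setminus B'$ are disjoint, and
$$\int_K\Omega+\int_{M\setminus B'}\Omega'=\operatorname{vol}K+\operatorname{vol}M-\operatorname{vol}B<\operatorname{vol}M.$$
So there is a volume form $\Omega''$, of total volume $\operatorname{vol}M$, that equals $\Omega$ near $K$ and equals $\Omega'$ near $M\setminus B'$.

Apply Moser's theorem with compact supports in the connected manifolds $M\setminus K$ and $B'$. We get diffeomorphisms $v_1$ and $v_2$, supported in these sets and isotopic to the identity, with $(v_1)_*\Omega=\Omega''$ and $(v_2)_*\Omega''=\Omega'$. Then $h_1=uv_2v_1$ preserves $\Omega$ and maps $K$ into $B$. By Moser's theorem with a parameter, $h_1$ is the endpoint of a volume-preserving isotopy $h_t$ starting at the identity. Let $X_t$ generate this isotopy.

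*Step 3: correcting the flux.* The map $H_1(B;\mathbb R)\to H_1(M;\mathbb R)$ is onto. By Poincaré duality, so is $H_c^{2n-1}(B;\mathbb R)\to H^{2n-1}(M;\mathbb R)$. Hence there is a smooth family of divergence-free fields $X_t'$, compactly supported in $B$, with $[\iota_{X_t'}\Omega]=[\iota_{X_t}\Omega]$. Let $k_t$ be their flow.

The isotopy $k_t^{-1}h_t$ is generated by $k_t^*(X_t-X_t')$. So $k_1^{-1}h_1$ is exact, and it maps $K$ into $B$. ∎

**Proposition 5.2.** *Let $A\subset M$ be compact with $\operatorname{vol}A<\operatorname{vol}B$. The compact sets $K$ such that some Hamiltonian diffeomorphism maps $A\cap K$ into $B$ form an ample family.*

*Proof.* Take $A'$ and $Z$ from Lemma 5.1. Lemma 3.1 gives an ample family of sets $K$, each with a Hamiltonian diffeomorphism $\tau$ such that $\tau(A)\subset A'$ and $\tau(K)\cap Z=\emptyset$. For each such $K$ there is an exact diffeomorphism $h$ with $h\tau(A\cap K)\subset B$. Choose $\delta>0$ such that the $\delta$-neighborhood of this compact set lies in $B$.

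By Theorem D and (A1), there is an ample family of sets $K'$ such that some Hamiltonian diffeomorphism $\phi$ is $\delta$-close to $h$ on $\tau(K')$. Then $\phi\tau(A\cap K\cap K')\subset B$. Apply (A2). ∎

**Proof of Theorem A.** The level sets of $H$ have measure zero. So there is a partition of unity $(\chi_i)$ on the interval $H(M)$ such that each set $A_i=\operatorname{supp}(\chi_i\circ H)$ has volume less than $\operatorname{vol}B$. Put $C=\max\sum_i|\chi_i'|$.

Let $\eta>0$. For each $i$, Proposition 5.2 gives a partition of unity $(g_{ij})_j$ with $\ell<\eta$ and Hamiltonian diffeomorphisms $\phi_{ij}$ such that $A_i\cap\operatorname{supp}g_{ij}\subset\phi_{ij}(B)$. The functions
$$f_{ij}=(\chi_i\circ H)\,g_{ij}$$
form a partition of unity subordinate to the cover $\{\phi_{ij}(B)\}$.

If $F=\sum x_{ij}f_{ij}$ with $|x_{ij}|\le1$, then $dF=\lambda\,dH+\xi$, where $|\lambda|\le C$ and $|\xi|\le\eta$. Since $\{H,H\}=0$, it follows that
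$$\nu(f)\le2C\|dH\|\,\eta+\eta^2 .$$
This tends to $0$ as $\eta\to0$. ∎

**Proof of Corollary B.** Let $\tau_s$ be the family from the proof of Lemma 3.1. Since $2\dim Y<\dim M$, parametric transversality gives arbitrarily small $s$ with $\tau_s(Y)\cap Y=\emptyset$. The Hamiltonian generating $\tau_s$ is $O(|s|)$. So $Y$ has a connected open neighborhood $B$ with $e(B)<\varepsilon$. Apply Theorem A, and note that displacement energy is invariant under Hamiltonian diffeomorphisms.

If $M$ is simply connected, take $B$ to be a small symplectic ball instead. ∎

## 6. Proof of Theorem E

We use the spectral invariant of the fundamental class [Oh], restricted to autonomous Hamiltonians. On every closed connected symplectic manifold $X$, with a suitable sign convention, it is a functional $c:C^\infty(X)\to\mathbb R$ with the following properties.

* **(S1)** $|c(F)-c(G)|\le\|F-G\|$.
* **(S2)** $c(F+G)\le c(F)+c(G)+\frac12\|\{F,G\}\|$.
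* **(S3)** If $F\ge0$, then $c(F)\le e(\operatorname{supp}F)$.
* **(S4)** If $F$ has no nonconstant periodic orbit of period at most $1$, then $c(F)=\max F$.

Property (S1) is a case of Hofer continuity. Property (S2) follows from the triangle inequality, Hofer continuity, and the estimate $\|G\circ\phi_F^{-t}-G\|\le t\|\{F,G\}\|$. Properties (S3) and (S4) are Propositions 3.1 and 4.1 of Usher [Us].

The summation argument below is that of [EPZ, P14]. The new step is to pass to $M\times T^2$, where disjoint sets can be displaced simultaneously.

**Lemma 6.1.** *Let $g_1,\dots,g_q\ge0$ be smooth functions on $M$. Suppose each is supported in a finite disjoint union of compact sets, each of displacement energy less than $E$. Put*
$$\eta=\Big\|1-\sum_kg_k\Big\|,\qquad P=\sum_k\|\{g_1+\dots+g_{k-1},g_k\}\| .$$
*Then $(1-\eta)t\le qE+Pt^2/2$ for all $t>0$.*

*Proof.* Fix $t$. By dilating a bump function, choose $\beta:\mathbb R^2\to[0,1]$ with $\max\beta=1$, supported in a closed disc $\Delta$, such that $t\beta$ has no nonconstant periodic orbit of period at most $1$.

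We claim that $\operatorname{supp}g_k\times\Delta$ is displaced in $M\times\mathbb R^2$ by a compactly supported Hamiltonian with values in $[0,E]$. Write $\operatorname{supp}g_k\subset\bigsqcup_iK_i$, and choose Hamiltonians $H_{i}$ that displace $K_i$ with energy less than $E$. After adding functions of time and reparametrizing time, we may assume $0\le H_i\le E$.

Let $\Delta_i$ be pairwise disjoint translates of $\Delta$. Let $\kappa_i$ be cutoff functions on $\mathbb R^2$, with disjoint compact supports, that equal $1$ near $\Delta_i$. Then $\sum_i\kappa_iH_i$ takes values in $[0,E]$ and displaces $\bigcup_iK_i\times\Delta_i$.

This last set is the image of $\bigcup_iK_i\times\Delta$ under the time-one map of $\sum_i\zeta_iL_i$. Here the $\zeta_i$ are cutoff functions on $M$, with disjoint supports, that equal $1$ near $K_i$, and $L_i$ is a compactly supported Hamiltonian on $\mathbb R^2$ that carries $\Delta$ to $\Delta_i$. Conjugating by this map proves the claim.

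All these Hamiltonians, for all $k$, are supported in the product of $M$ with a large square. So we may regard them as Hamiltonians on $X=M\times T^2$ for a large torus. By (S3), $c(t\beta g_k)\le E$. By (S4), $c(t\beta)=t$. Also $\{\beta F,\beta G\}=\beta^2\{F,G\}$ for functions $F,G$ on $M$. Now (S1) and repeated use of (S2) give
$$(1-\eta)t\le c\Big(t\beta\sum_kg_k\Big)\le qE+Pt^2/2.\qquad∎$$

**Proof of Theorem E.** Let $f=(f_1,\dots,f_N)$ be subordinate to $\mathcal U$. Let $E>e(\mathcal U)$ and $\nu>\nu(f)$.

*The degree bound.* Color the members of $\mathcal U$ with $q=d+1$ colors so that members of the same color are disjoint. Let $g_k$ be the sum of the $f_i$ of color $k$. Lemma 6.1 applies with $\eta=0$ and $P\le q\nu$. Taking $t=1/(q\nu)$ gives $\nu E\ge1/(2q^2)$.

*The multiplicity bound.* Append a zero function if necessary, so that $N>m$. For $y\in\mathbb R^N$ let $y_{(1)}\ge\dots\ge y_{(N)}$ be its coordinates in decreasing order. On the image of $f:M\to\mathbb R^N$ we have $y_{(m+1)}=0$, and therefore
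$$\sum_{k=1}^mk\,(y_{(k)}-y_{(k+1)})=1.$$
For $\delta>0$ and $1\le k\le m$ put
$$b_k(y)=\max\{0,\ k(y_{(k)}-y_{(k+1)})-\delta\}.$$

The coordinate of rank $l$ enters only $b_l$ and $b_{l-1}$, and it does so with opposite signs. Hence the partial derivatives of each $b_k$, and of each sum $b_1+\dots+b_k$, lie in $[-m,m]$ almost everywhere.

Convolve all the $b_k$ with the same sufficiently concentrated mollifier. The resulting smooth functions $\tilde b_k$ obey the same derivative bounds, and $\tilde b_k$ is supported in $\{y_{(k)}>y_{(k+1)}\}$. This set is the disjoint union, over the $k$-element subsets $J\subset\{1,\dots,N\}$, of the open sets
$$W_J=\Big\{\min_{i\in J}y_i>\max_{i\notin J}y_i\Big\}.$$
Moreover $f^{-1}(W_J)\subset U_i$ for every $i\in J$.

So Lemma 6.1 applies to $g_k=\tilde b_k\circ f$, with $q=m$. By the chain rule and the definition of $\nu(f)$, each of the $m$ terms of $P$ is at most $m^2\nu$. As $\delta$ and the width of the mollifier tend to zero, so does $\eta$. Thus $t\le mE+m^3\nu t^2/2$ for all $t>0$. Taking $t=1/(m^3\nu)$ gives $\nu E\ge1/(2m^4)$. ∎

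## 7. Proof of Theorem F

We use two facts about a closed Riemannian manifold of dimension $k$.

* If the manifold is essential, it contains a noncontractible loop of length at most six times its filling radius (Gromov [Gr, Lemma 1.2.B]).
* If its filling radius is at least $R$, it contains a ball of radius $R$ and volume at least $\delta_kR^k$, where $\delta_k>0$ depends only on $k$ (Guth [Gu, Theorem 1]).

We apply them to a metric adapted to the partition of unity. A related linear algebra estimate appears in [BLT].

**Lemma 7.1.** *Let $f$ be a partition of unity, let $\nu>\nu(f)$, and put $L=\sqrt{2n\nu}$. There is a Riemannian metric on $M$ whose volume form is at most $\Omega$ and for which $\sum_i|df_i(v)|\le L|v|$ for all $v$.*

*Proof.* Let $\Pi$ be the Poisson bivector. For $x\in M$ put
$$C_x=\Big\{\sum_it_i\,d_xf_i:\ |t_i|\le1\Big\}\subset T_x^*M.$$
Choose a centrally symmetric convex body $C'$ that contains $C_x$ in its interior and satisfies $|\Pi|<\nu$ on $C'\times C'$. By John's theorem there is a centered ellipsoid $\mathcal E$ with $\mathcal E\subset C'\subset\sqrt{2n}\,\mathcal E$. Write $\mathcal E=\{q\le\nu\}$, where $q$ is a positive definite quadratic form on $T_x^*M$. Then
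$$2|\Pi(\alpha,\beta)|<q(\alpha)+q(\beta)\quad\text{for }(\alpha,\beta)\ne0,\qquad\text{and}\qquad q<L^2\ \text{ on }C_x.$$
These conditions are open in $(x,q)$ and convex in $q$. Patching local choices, we get a smooth metric whose dual quadratic form satisfies them everywhere.

The second condition gives $\sum_i|df_i(v)|\le L|v|$. By the first, in a suitable orthonormal basis $\Pi=\sum_l\lambda_l\,e_l\wedge e_l'$ with $0<\lambda_l<1$. So $\Omega$ equals $\prod_l\lambda_l^{-1}$ times the Riemannian volume form. ∎

**Proof of Theorem F.** Let $f$ be subordinate to $\mathcal U$, let $\nu>\nu(f)$, and use the metric of Lemma 7.1. By Lemma 2.2, every loop of length less than $2/L$ lies in some $U_i$, so it is contractible. By Gromov's inequality, the filling radius is at least $R=1/(3L)$. By Guth's theorem, some ball $B(x,R)$ has Riemannian volume at least $\delta_{2n}R^{2n}$. Its $\Omega$-volume is at least as large.

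For $y\in B(x,R)$ we have
$$\sum_{i:\,y\notin U_i}f_i(x)\le\sum_i|f_i(x)-f_i(y)|\le LR=\tfrac13 .$$
Hence $\sum_if_i(x)\mathbf 1_{U_i}\ge\frac23$ on $B(x,R)$. Integrating,
$$\max_i\operatorname{vol}U_i\ \ge\ \sum_if_i(x)\operatorname{vol}U_i\ \ge\ \tfrac23\,\delta_{2n}\,(18n\nu)^{-n}.$$
This proves the first assertion.

A symplectic ball of capacity $a$ has volume $a^n/n!\le a^n$. By the energy–capacity inequality [Us], its displacement energy is at least $a$. The second assertion follows. ∎
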